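\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RP}{\R{\mathbb P}}
\newcommand{\E}{{\mathbf E}\,}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newenvironment{rems}{\medskip\noindent{\it Remarks:\/} }{\medskip}

\begin{document}

\title[Isotopy Type of Non-Gaussian Random Varieties]
{Universality of the Isotopy Type of Non-Gaussian Random Real Algebraic Varieties}
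\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Local correlations between zeros of a Kostlan random polynomial are known to be universal. We prove that the entire topology of the real zero set is universal, in every dimension and codimension. Suppose that the coefficients are independent and identically distributed, with mean $0$, variance $1$, third moment $0$, a finite moment of order greater than $4$, and no atom at $0$; random signs are an example. Then the total variation distance between the law of the isotopy type of the zero set and its Gaussian counterpart tends to zero as the degree grows. For plane curves the condition on the third moment is necessary: we compute the shift that a nonzero third moment produces in the Euler characteristic. The proofs rest on a coupling of two ensembles with three common moments whose error, away from the coordinate points, is smaller than any prescribed power of the degree, even for discrete coefficients.
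\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Zero sets of random polynomials are studied for two different reasons. In quantum chaos they model zeros and nodal lines of eigenfunctions \cite{BBL}, \cite{BS}. In real algebraic geometry they give a statistical version of Hilbert's sixteenth problem, in which one asks which arrangements of the components of a real variety are typical. For Gaussian coefficients there are results on the number of real solutions \cite{Kos}, \cite{ShSm}, \cite{Da}, \cite{AADL}, on components and Betti numbers \cite{NS}, \cite{GW}, on rare arrangements \cite{DL}, and on percolation of nodal lines \cite{BG}, \cite{BMW}. The universality problem asks to what extent such results depend on the coefficients being Gaussian.

Fix $1\le p\le d$ and consider the system of $p$ homogeneous polynomials
\begin{equation}\label{POLY}
f_n(x)=\sum_{|k|=n}\xi_k\,\mu_k(x),\qquad
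\mu_k(x)=\binom nk^{1/2}x^k,\qquad \binom nk=\frac{n!}{k_0!\cdots k_d!}\,.
\end{equation}
Here $x\in\R^{d+1}$, $k\in\Z_+^{d+1}$, and all entries of the vectors $\xi_k\in\R^p$ are independent copies of a real random variable $\xi$ such that
\begin{equation}\label{MOM}
\E\xi=0,\qquad \E\xi^2=1,\qquad \E|\xi|^{4+\eta}<\infty\quad\text{for some }0<\eta\le1 .
\end{equation}
We do not assume that $\xi$ has a density. We write $Z(f_n)\subset\RP^d$ for the real zero set, and $g_n$ for the system (\ref{POLY}) with standard Gaussian coefficients $\gamma_k$. This is the Kostlan, or SO$(d+1)$, ensemble. Its components have covariance $\langle x,y\rangle^n$, so its law is invariant under rotations. The law of $f_n$ in general has no such invariance.

Bleher and Di \cite{BD} proved, for $d=1$ and coefficients with a smooth density, that the scaled correlation functions of real zeros are universal away from the origin, and that universality fails at distance $O(n^{-1/2})$ from it. They also formulated multivariate extensions. Local universality in one variable was later obtained without smoothness by Tao and Vu \cite{TV} and by Nguyen and Vu \cite{NV}; see \cite{FK} for the mean number of real zeros. Fluctuations are more delicate. Aguirre and Nguyen \cite{AN} recently proved a central limit theorem for the number of real zeros of Weyl polynomials with symmetric subgaussian coefficients, and they state the corresponding assertion for (\ref{POLY}), with $d=1$, as part of a conjecture. For trigonometric polynomials even the leading term of the variance is not universal \cite{BCP}.

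Each of these results concerns a local statistic or a sum of local statistics. The isotopy type of $Z(f_n)$, that is, its class under ambient isotopies of $\RP^d$, is an object of a different kind. It records how all the components are shaped, nested and linked, and a change of sign of one critical value anywhere can alter it. Our main result (Theorem \ref{main}) is that if $\E\xi^3=0$ and $\PP(\xi=0)=0$, then
\begin{equation}\label{TV}
\lim_{n\to\infty}\ \sup_{\mathcal T}\,
\bigl|\PP\{\text{type of }Z(f_n)\in\mathcal T\}-\PP\{\text{type of }Z(g_n)\in\mathcal T\}\bigr|=0,
\end{equation}
where $\mathcal T$ runs over all sets of isotopy types. Thus every limit theorem in distribution for a topological invariant of the Gaussian ensemble holds, with the same centering and scaling, for polynomials with random signs. We also show (Theorem \ref{skew}) that for plane curves (\ref{TV}) is false whenever $\E\xi^3\ne0$.

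The difficulty is one of precision. A Kostlan polynomial has of order $n^{d/2}$ critical points on the sphere, and its smallest critical value is of order $n^{-d/2}$. Strong approximations of the Koml\'os--Major--Tusn\'ady type \cite{KMT}, which were applied to level sets of shot noise fields by Lachi\`eze-Rey and Muirhead \cite{LM}, have an error of the size of one summand, here $n^{-d/4}$. We construct a coupling with error $n^{-A}$, for any $A$, away from the coordinate points (Theorem \ref{coupling}). As in the theory of asymptotic equivalence of experiments \cite{GN}, \cite{Ca}, we divide the coefficients into blocks, add a smoothing noise, and compare product measures. Independent noise in each block would be far too large. We use instead a noise that nearly cancels between neighboring blocks, in the spirit of sigma-delta quantization \cite{DD}, and we show that its smoothing effect propagates from block to block along a tree. At the coordinate points the nonuniversality found in \cite{BD} persists. We prove, by averaging over rotations, that it leaves no trace in the isotopy type.

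Section \ref{basic} contains preliminary estimates. In sections \ref{coup1}--\ref{coup2} we formulate and prove the coupling theorem, and deduce the universality of crossing probabilities. In sections \ref{iso1}--\ref{iso2} we prove (\ref{TV}). Sections \ref{skew1}--\ref{skew2} treat coefficients with a nonzero third moment. Section \ref{conclusion} lists open questions, and three technical lemmas are proved in the Appendix.

\section{Weights and Nonsingular Zeros}\label{basic}

Throughout, $n$ is large, and $C,c$ denote positive constants that do not depend on $n$. They may depend on $d$, on the laws of the coefficients, and on the exponent $A$ introduced below. We work on the unit sphere $S^d$. The points $\pm e_0,\dots,\pm e_d$ are the {\it coordinate points}, and
\[
r(x)=1+\sqrt n\,\dist\bigl(x,\{\pm e_0,\dots,\pm e_d\}\bigr).
\]
For a system $F$ of $p$ real homogeneous polynomials of degree $n$ and for $x\in S^d$, set
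\begin{align*}
\|F\|_x&=\max\bigl\{|F(x+v)|:\ v\in x^\perp\otimes\C,\ |v|\le n^{-1/2}\bigr\},\\
\de_x(F)&=\max\bigl\{|F(x)|,\ n^{-1/2}s_{\min}(d_xF)\bigr\},
\end{align*}
where $s_{\min}(d_xF)$ is the least of the $p$ singular values of the differential along the sphere. By the Cauchy inequalities, the derivatives of $F|_{S^d}$ of order $l$ at $x$ are $O(n^{l/2}\|F\|_x)$, and
\begin{equation}\label{lip}
|\de_x(F)-\de_x(F')|\le\|F-F'\|_x .
\end{equation}
We call $F$ {\it nonsingular} if $\de_x(F)>0$ for all $x\in S^d$. The connected components of the set of nonsingular systems are called {\it chambers}. By the isotopy theorem, the isotopy type of $Z(F)$ is constant on each chamber. Applying (\ref{lip}) along a segment, we see that
\begin{equation}\label{stab}
\|F-F'\|_x<\de_x(F)\ \text{ for all }x\quad\Longrightarrow\quad F,F'\text{ lie in the same chamber.}
\end{equation}

A {\it unit cap} is a ball $K\subset S^d$ of radius $n^{-1/2}$. Let $M_K(F)$ be the maximum of $\|F\|_x$ over the concentric ball of twice the radius. Put $\Omega_x=\{x+v:\ v\in x^\perp\otimes\C,\ |v|\le 8n^{-1/2}\}$. If $K$ has center $x$, every complex point that enters $M_K(F)$ has the form $(1+O(1/n))(x+v)$ with $v\in x^\perp\otimes\C$ and $|v|\le4n^{-1/2}$. By homogeneity and the mean value inequality, $M_K(F)$ is at most $C$ times the average of $|F|$ over $\Omega_x$. Hence, for random $F$ and $q\ge1$,
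\begin{equation}\label{mv}
\|M_K(F)\|_{L^q}\le C\sup_{z\in\Omega_x}\|F(z)\|_{L^q}.
\end{equation}
Also $\sum_k|\mu_k(z)|^2=|z|^{2n}\le C$ on $\Omega_x$. In particular, $\E M_K(f_n)\le C$.

The weights $\mu_k$ are localized. Set
\[
\hat k=\bigl(\sqrt{k_0/n},\dots,\sqrt{k_d/n}\,\bigr),\qquad w_k=\mu_k(\hat k),\qquad x^+=(|x_0|,\dots,|x_d|).
\]

\begin{lem}\label{weights}
For $x\in S^d$ and $z\in\Omega_x$,
\begin{equation}\label{loc}
|\mu_k(z)|\le Cw_k\,e^{-n|x^+-\hat k|^2/4},\qquad w_k^4\asymp n\prod_{i=0}^d(1+k_i)^{-1}.
\end{equation}
Moreover, $\max_k|\mu_k(z)|\le Cr(x)^{-1/2}$, and $\sum_{\hat k\in K}w_k^2\le C$ for every unit cap $K$.
\end{lem}

\begin{proof}
The estimate of $w_k$ is the Stirling formula. If $y\in S^d$ has nonnegative coordinates, then $\ln t\le t-1$ gives
\[
\ln\frac{\mu_k(y)}{w_k}=n\sum_{k_i>0}\hat k_i^2\ln\frac{y_i}{\hat k_i}\le n\bigl(\langle y,\hat k\rangle-1\bigr)=-\frac n2|y-\hat k|^2 .
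\]
Apply this to $y_i=|z_i|/|z|$. Since $|z|^n\le C$ and $|y-x^+|\le Cn^{-1/2}$, we get (\ref{loc}). The next assertion follows from $w_k\le Cr(\hat k)^{-1/2}$ and $r(x)\le r(\hat k)+2\sqrt n\,|x^+-\hat k|$. Finally, if $\hat k,\hat l\in K$, then $|\sqrt{k_i}-\sqrt{l_i}|\le2$ for all $i$. So $w_k\asymp w_l$, and for fixed $l$ there are at most $Cw_l^{-2}$ such $k$.
\end{proof}

We call a random system {\it smoothed} if it has the form $F=\sigma g_n+\tilde f$, where $\frac12\le\sigma\le1$ and $\tilde f$ is independent of $g_n$ and has independent, identically distributed, bounded, centered coefficients in the basis $\mu_k$. The case $F=g_n$ is included. By (\ref{mv}) and the Rosenthal inequality, every moment of $M_K(F)$ is bounded uniformly in $n$ and $K$. The next lemma is a stability estimate of the kind used in \cite{NS}.

\begin{lem}\label{margin}
If $F$ is smoothed, $K$ is a unit cap and $0<t\le1$, then
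\begin{equation}\label{mar1}
\PP\{\min_{x\in K}\de_x(F)\le t\}\le Ct^{1/2},
\end{equation}
where $C$ depends on $F$ only through a bound for $\E M_K(F)^d$. In particular, $F$ is almost surely nonsingular, and for $A\ge2d+2$ and $T\ge1$,
\begin{equation}\label{mar2}
\PP\{\de_x(F)>3r(x)^{-A}\text{ whenever }r(x)\ge T\}\ge1-C/T .
\end{equation}
\end{lem}

\begin{proof}
Given $\tilde f$, the entries of $F(x)$ and $n^{-1/2}d_xF$ are independent Gaussians of variance $\sigma^2$. If a $p\times d$ matrix has $s_{\min}\le t$, then one of its rows is within $\sqrt p\,t$ of the span of the others. Therefore
\begin{equation}\label{onept}
\PP\{\de_x(F)\le t\}\le Ct^p\,t^{d-p+1}=Ct^{d+1}.
\end{equation}
On the doubled cap, $\de_x(F)$ has Lipschitz constant at most $C\sqrt n\,M_K(F)$. So if $\min_K\de_x(F)\le t$ and $M_K(F)\le\Lambda$, where $\Lambda\ge1$, then $\de_x(F)\le Ct$ on a ball of radius $t/(\Lambda\sqrt n)$ inside the doubled cap. By (\ref{onept}) and the Markov inequality for the volume of such points, this has probability at most $Ct\Lambda^d$. Since $\PP\{M_K(F)>\Lambda\}\le C\Lambda^{-d}$, the choice $\Lambda^d=t^{-1/2}$ gives (\ref{mar1}). The shell $m\le r(x)\le m+1$ is covered by $Cm^{d-1}$ unit caps, and summation over $m$ gives (\ref{mar2}).
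\end{proof}

\section{Global Coupling Away from the Coordinate Points}\label{coup1}

\begin{theo}\label{coupling}
Let $\xi$ and $\xi'$ satisfy (\ref{MOM}) and $\E\xi^3=\E\xi'^3$, and let $f_n$, $f_n'$ be the corresponding systems. There is $c>0$, and for every $A>0$ there is $C>0$, with the following property. For all $n$ and all $T\ge1$, the two systems can be defined on one probability space so that, with probability at least $1-CT^{-c}$,
\begin{equation}\label{coup}
\|f_n-f_n'\|_x\le r(x)^{-A}\qquad\text{for all $x\in S^d$ with }r(x)\ge T .
\end{equation}
\end{theo}

On a fixed compact set without coordinate points we may take $T$ of order $\sqrt n$. The error is then $O(n^{-A/2})$, and the exceptional probability is $O(n^{-c/2})$. This has a consequence for percolation. A set $\mathcal E$ of functions is {\it increasing} if $F\in\mathcal E$ and $F'\ge F$ imply $F'\in\mathcal E$.

\begin{cor}\label{cross}
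Let $p=1$, and let $\xi$ satisfy (\ref{MOM}) and $\E\xi^3=0$. Let $E$ be a compact subset of an open hemisphere that contains no coordinate point. Then, uniformly over all increasing Borel sets $\mathcal E\subset C(E)$,
\[
\bigl|\PP\{f_n|_E\in\mathcal E\}-\PP\{g_n|_E\in\mathcal E\}\bigr|\le C_E\,n^{-c}.
\]
Here it is $E$, and not the hemisphere, that is required to avoid the coordinate points.
\end{cor}

\begin{proof}
Choose $v$ with $\langle x,v\rangle\ge1$ on $E$. Let $H=|x|^n$ for even $n$ and $H=|x|^{n-1}\langle x,v\rangle$ for odd $n$. Then $H\ge1$ on $E$. The coefficients of $H$ in the basis $\mu_k$ are bounded, because $\binom ml^2\le\binom{2m}{2l}$. Hence the laws of $g_n\pm tH$ are within $Ctn^{d/2}$ of that of $g_n$ in total variation. Take $t=n^{-d}$. By Theorem \ref{coupling}, $g_n-tH\le f_n\le g_n+tH$ on $E$ with probability $1-O(n^{-c})$.
\end{proof}

\begin{rem}
For $d=2$, the existence of a crossing of a quadrilateral in $E$ by the set $\{f_n>0\}$ is an increasing event. So the Russo--Seymour--Welsh estimates of \cite{BMW} for nodal domains hold in $E$ for random signs. If the Gaussian crossing probabilities converge, as the percolation picture of \cite{BS} predicts, then the limit is universal.
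\end{rem}

\section{Proof of Theorem \ref{coupling}}\label{coup2}

Let $R=2^{s_0}$, with $s_0$ an integer, and let $J_R$ be the set of indices $k$ all of whose coordinates but one are less than $R$. We prove a more precise statement, which is also needed in section \ref{iso2}. In this section the constants do not depend on $R$.

\begin{prop}\label{far}
Let $\xi,\xi'$ be as in Theorem \ref{coupling}, and let $A>0$. There is $R_0$ such that for $R_0\le R\le n/(2d+2)$ the following holds. There are a nonrandom set $U\subset\{c\sqrt R\le r(x)\le C\sqrt R\}$, covered by $R^{1/20}$ unit caps, and a coupling of $(\xi_k)_{k\notin J_R}$ with $(\xi'_k)_{k\notin J_R}$, such that with probability at least $1-CR^{-c}$ the system $\Delta=\sum_{k\notin J_R}(\xi_k-\xi_k')\mu_k$ satisfies
\begin{equation}\label{Delta}
\|\Delta\|_x\le R^{-1}r(x)^{-A}\quad(x\notin U),\qquad\quad \|\Delta\|_x\le R^{-1/6}\quad(x\in U).
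\end{equation}
\end{prop}

The $p$ components are coupled independently of each other. All estimates below have room for constant factors, so we take $p=1$. Put $\kappa=\eta/4$ and $\ep=\kappa/(24d)$.

\medskip
{\it Blocks.} We describe the blocks of the chart in which $k$ is parametrized by $(k_1,\dots,k_d)$. The other $d$ charts are obtained by permuting the coordinates. Fix the parities $o_i\in\{0,1\}$ and write $k_i=2b_i+o_i$ for $1\le i\le d$. Let $I_0=\{0\}$, and $I_m=[2^{m-1},2^m)\cap\Z$ for $m\ge1$. The vectors $b$ are divided into {\it boxes} $I_{j_1}\times\dots\times I_{j_d}$, on which $1+k_i\asymp2^{j_i}$. The {\it level} of a box is $s=\max j_i$. Call the direction $i$ {\it long} if $j_i\ge4\ep s$, and set
\[
\ell_i=2^{\lfloor j_i/2-\ep s\rfloor}\ \text{ if $i$ is long},\qquad \ell_i=1\ \text{ otherwise}.
\]
Cut the box into congruent {\it blocks} $Q$ with sides $\ell_1,\dots,\ell_d$. Every long side is at least $2^{\ep s-1}$. The {\it corner} $k^Q$ of $Q$ is its point with the least $k_1,\dots,k_d$. Let $Q^*$ be obtained from $Q$ by keeping the corner and tripling the long sides.

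We retain the blocks with $s\ge s_0$ and $k_0^Q\ge n/(d+1)$. For these, $2^s\le n$, and $k_0>n/(2d+2)$ on $Q^*$. So $Q^*$ consists of indices outside $J_R$, and $r(\hat k^Q)\asymp2^{s/2}$. An index $k\notin J_R$ lies in a retained block of the chart that omits its largest coordinate, and in at most one block of each chart. From now on, $Q$ runs over the retained blocks of all charts and parities. There are at most $C2^{ds}$ indices in blocks of level $s$.

Since the covering has multiplicity at most $d+1$, Hall's marriage theorem gives disjoint subsets of the blocks $Q$, of sizes $\lfloor|Q|/(d+1)\rfloor$. After distributing the remaining points, we obtain a partition of the complement of $J_R$ into sets $B_Q\subset Q$ with
\[
N_Q:=|B_Q|\ge|Q|/(2d+2).
\]
A box contains at most $2^{|j|}/|Q|$ blocks, where $|j|=\sum j_i\ge s$, and $|Q|\ge2^{|j|/2-2d\ep s-d}$. Hence
\begin{equation}\label{sumN}
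\sum_QN_Q^{-1-\kappa}\le C\sum_{|j|\ge s_0}2^{|j|-(2+\kappa)(1/2-2d\ep)|j|}
\le C\sum_{|j|\ge s_0}2^{-\kappa|j|/4}\le CR^{-\kappa/8}.
\end{equation}

\medskip
{\it Trees.} We assign to most blocks $Q$ a {\it parent} $Q^-$ of the same chart and parities. If $Q$ can be shifted by $-\ell_i$ in a long direction $i$ without leaving its box, let $Q^-$ be one such shift. If this is impossible and $s>s_0$, choose $i$ with $j_i=s$, decrease the coordinate $b_i$ of the corner by one, and let $Q^-$ be the block containing the resulting point. The remaining blocks are {\it roots}. They have level $s_0$, and their number is at most
\begin{equation}\label{roots}
Cs_0^d\,R^{4d\ep}\le Cs_0^d\,R^{1/24}.
\end{equation}
A parent is a retained block of level $s$ or $s-1$, with a smaller corner. So the blocks can be listed with each parent before its children. Moreover,
\begin{equation}\label{parent}
Q\subset(Q^-)^* .
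\end{equation}
This is clear for a shift. In the second case every long direction of $Q$ is long for $Q^-$. In the direction $i$ the two blocks are adjacent and $\ell_i\le2\ell_i^-$. In any other long direction $l$ of $Q$ they begin at the same place and $\ell_l\le\ell_l^-$. In the remaining directions the single coordinate of $Q$ is in the range of $Q^-$.

\medskip
{\it Block moments.} Let $V_Q$ be the space of real polynomials of degree at most $D$ in the long variables of $Q$, with
\[
\langle u,v\rangle_Q=\sum_{k\in B_Q}u(k)v(k),\qquad |u|_Q^2=\langle u,u\rangle_Q .
\]
The next three lemmas hold when $R_0$ is large. They are proved in the Appendix. The first one fixes $D$, and the second shows in particular that $\langle\cdot,\cdot\rangle_Q$ is a scalar product.

\begin{lem}\label{approx}
There is $D=D(A,d,\eta)$ such that for every block $Q$ of level $s$, every $x\in S^d$ and every $z\in\Omega_x$, some $v\in V_Q\otimes\C$ satisfies
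\[
\max_{k\in Q^*}|\mu_k(z)-v(k)|\le C2^{-(d+2)s}r(x)^{-A}.
\]
\end{lem}

\begin{lem}\label{remez}
There is $C_1$ such that $\max_{k\in Q^*}|u(k)|\le C_1N_Q^{-1/2}|u|_Q$ for all $Q$ and all $u\in V_Q$.
\end{lem}

Define independent random vectors $S_Q\in V_Q$ by $\langle S_Q,u\rangle_Q=\sum_{k\in B_Q}\xi_ku(k)$, and let $\nu_Q$ be the law of $S_Q$. Define $S'_Q,\nu'_Q$ in the same way from $\xi'$. Fix a smooth function $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\psi_\lambda$ be the Schwartz function on $V_Q$ with Fourier transform $\chi_0(|u|_Q/\lambda)$. Put $C_2=2C_1+1$. We write $\|\cdot\|_1$ for the total variation norm of a signed measure.

\begin{lem}\label{edge}
There are $\tau>0$ and probability densities $q_Q,q_Q'$ on $V_Q$ such that, for $\tau\sqrt{N_Q}\le\lambda\le C_2\tau\sqrt{N_Q}$,
\[
\|\nu_Q*\psi_\lambda-q_Q\|_1+\|\nu'_Q*\psi_\lambda-q'_Q\|_1\le CN_Q^{-1-\kappa},
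\qquad \int\frac{(q_Q-q_Q')^2}{q_Q'}\le CN_Q^{-2}.
\]
\end{lem}

\medskip
{\it The noise.} Let $V=\bigoplus_QV_Q$, $S=(S_Q)$ and $S'=(S_Q')$. For $u=(u_Q)\in V$ define $L_Qu\in V_Q$ by
\[
L_Qu=\frac{u_Q-u_{Q^-}|_Q}{\tau\sqrt{N_Q}}\,,
\]
where the second term is omitted if $Q$ is a root. Let $\omega_Q\in V_Q$ be independent random vectors, independent of $S$, with Schwartz densities and with characteristic functions supported in the unit ball. We take their laws to depend only on $\dim V_Q$. (A suitable density is the normalized square of the Fourier transform of a smooth radial bump supported in the ball of radius $1/2$.) Define $W\in V$ by
\[
\langle W,u\rangle=\sum_Q\langle\omega_Q,L_Qu\rangle_Q ,
\]
and let $W'$ be defined in the same way from vectors $\omega_Q'$ independent of $S'$. The following lemma is the central step.

\begin{lem}\label{prop}
The laws of $S+W$ and $S'+W'$ are within $CR^{-\kappa/16}$ in total variation.
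\end{lem}

\begin{proof}
Number the blocks $1,\dots,m$, with parents first. Let $\mathsf w$ be the law of $W$, and set
\[
\rho_i=\nu_i*\psi_{\tau\sqrt{N_i}}\,,\qquad \tilde\rho_i=\nu_i*\psi_{C_2\tau\sqrt{N_i}}\,,\qquad
\pi_i=\rho_1\otimes\dots\otimes\rho_i\otimes\nu_{i+1}\otimes\dots\otimes\nu_m .
\]
Then $\pi_0*\mathsf w$ is the law of $S+W$. By Lemma \ref{edge} and (\ref{sumN}), all partial products of the norms $\|\rho_i\|_1$ are bounded by $C$.

Let $Q$ be the $i$-th block, and suppose that the Fourier transform of $\pi_{i-1}*\mathsf w$ does not vanish at $u$. Then $|L_Qu|_Q\le1$. If $Q$ has a parent, then the factor $\nu_{Q^-}$ has already been replaced by $\rho_{Q^-}$, so that $|u_{Q^-}|_{Q^-}\le2\tau\sqrt{N_{Q^-}}$. By Lemma \ref{remez} and (\ref{parent}), $|u_{Q^-}(k)|\le2C_1\tau$ on $Q$. Whether or not $Q$ is a root, we conclude that
\[
|u_Q|_Q\le C_2\tau\sqrt{N_Q}\,.
\]
In this range the Fourier transforms of $\nu_i$ and $\tilde\rho_i$ agree. Hence $\pi_{i-1}*\mathsf w$ does not change if its factor $\nu_i$ is replaced by $\tilde\rho_i$. It follows that
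\[
\|\pi_{i-1}*\mathsf w-\pi_i*\mathsf w\|_1\le C\|\tilde\rho_i-\rho_i\|_1\le CN_i^{-1-\kappa}.
\]
Also $\|\pi_m-\bigotimes q_i\|_1\le C\sum N_i^{-1-\kappa}$. Thus the law of $S+W$ is within $CR^{-\kappa/8}$ of $(\bigotimes q_i)*\mathsf w$, and the same holds with primes. Finally, by the Cauchy--Schwarz inequality,
\[
\Bigl\|\bigotimes q_i-\bigotimes q_i'\Bigr\|_1^2\le\prod_i(1+CN_i^{-2})-1\le CR^{-\kappa/8}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{far}]
Take a maximal coupling of $S+W$ and $S'+W'$. Then sample $((\xi_k),(\omega_Q))$ and $((\xi'_k),(\omega'_Q))$ from their conditional laws given these sums. We work on the event $S+W=S'+W'$.

Fix $x$ and $z\in\Omega_x$, and let $m(k)$ be the real or the imaginary part of $\mu_k(z)$. Let $u_Q$ be the orthogonal projection of $m|_{B_Q}$ onto $V_Q$. Since $S-S'=W'-W$,
\begin{equation}\label{ident}
\sum_{k\notin J_R}(\xi_k-\xi_k')m(k)=\sum_Q\langle\omega'_Q-\omega_Q,L_Qu\rangle_Q
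+\sum_Q\sum_{k\in B_Q}(\xi_k-\xi_k')\bigl(m(k)-u_Q(k)\bigr).
\end{equation}
For every $v\in V_Q$ we have $|u_Q-v|_Q\le\sqrt{N_Q}\max_Q|m-v|$. So Lemmas \ref{approx} and \ref{remez} give
\[
\max_{Q^*}|m-u_Q|\le C2^{-(d+2)s}r(x)^{-A}.
\]
If $Q$ is not a root, then by (\ref{parent}) both $u_Q$ and $u_{Q^-}$ approximate $m$ on $Q$, and $|L_Qu|_Q$ obeys the same bound. Therefore the right side of (\ref{ident}), without the noise terms of the roots, is at most $C\Theta\,r(x)^{-A}$ in absolute value, where
\[
\Theta=\sum_Q2^{-(d+2)s}\Bigl(|\omega_Q|_Q+|\omega_Q'|_Q+\sum_{k\in B_Q}(|\xi_k|+|\xi_k'|)\Bigr).
\]
This variable does not depend on $x,z$, and $\E\Theta\le CR^{-2}$. So $\Theta\le R^{-3/2}$ with probability $1-O(R^{-1/2})$.

For a root $Q$, put $t_Q(x)=\sqrt n\,|x^+-\hat k^Q|$. On $Q$ we have $w_k\le CR^{-1/4}$ and $\sqrt n\,|\hat k-\hat k^Q|\le C$. By (\ref{loc}),
\[
|L_Qu|_Q\le\tau^{-1}\max_Q|m|\le CR^{-1/4}e^{-t_Q(x)^2/8}.
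\]
By (\ref{roots}), the sum of $|\omega_Q|_Q+|\omega'_Q|_Q$ over the roots is at most $R^{1/15}$ with probability $1-O(R^{-1/60})$. On the intersection of these events, for all $x$,
\[
\|\Delta\|_x\le CR^{-3/2}r(x)^{-A}+CR^{-11/60}\max_{Q\text{ root}}e^{-t_Q(x)^2/8}.
\]
Let $U$ be the set where $t_Q(x)\le\ln R$ for some root $Q$. It has the required position, and by (\ref{roots}) the required size. Since $r(x)\le C(\sqrt R+t_Q(x))$ for every root, (\ref{Delta}) follows for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coupling}]
We may assume that $T$ is large, and that $T\le1+2\sqrt n$, since otherwise (\ref{coup}) is vacuous. Apply Proposition \ref{far} with $T/2<R\le T$. Then $U\subset\{r<T\}$. Choose the coefficients with $k\in J_R$ independently of the rest. For these $k$ we have $r(\hat k)\le C\sqrt T$, so $\|\mu_k\|_x\le Ce^{-cr(x)^2}$ when $r(x)\ge T$. Also $\sum_{k\in J_R}(|\xi_k|+|\xi'_k|)\le T^{d+1}$ with probability $1-O(1/T)$. Together with (\ref{Delta}), this proves (\ref{coup}).
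\end{proof}

\section{Universality of the Isotopy Type}\label{iso1}

We now state the main result. It implies (\ref{TV}), because the nonsingular systems of a given isotopy type form a union of chambers.

\begin{theo}\label{main}
Let $1\le p\le d$. Assume that $\xi$ satisfies (\ref{MOM}), $\E\xi^3=0$ and $\PP(\xi=0)=0$. Then $f_n$ is nonsingular with probability tending to one, and
\begin{equation}\label{mainTV}
\lim_{n\to\infty}\ \sup_{\mathcal E}\,\bigl|\PP\{f_n\in\mathcal E\}-\PP\{g_n\in\mathcal E\}\bigr|=0,
\end{equation}
where $\mathcal E$ runs over all unions of chambers. In particular, $f_n$ and $g_n$ can be coupled so that, with probability tending to one, an isotopy of $\RP^d$ carries $Z(f_n)$ onto $Z(g_n)$.
\end{theo}

\begin{rems}
1. For $p=d$, the laws of the numbers of real solutions of $f_n=0$ and of $g_n=0$ merge in total variation. In particular, the central limit theorems of \cite{Da}, \cite{AADL} hold for $f_n$ with the Gaussian normalization. For $p=1$, the number of components divided by $n^{d/2}$ converges in probability to the constant of Nazarov and Sodin \cite{NS}. The theorem applies equally to invariants that are not sums of local terms, such as the depth of the deepest nest of ovals or the largest Betti number of a single component. It requires no knowledge of their Gaussian distribution.

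2. If $\PP(\xi=0)>0$, then $f_n$ is singular at $e_0$ with probability at least $\PP(\xi=0)^{p(d+1)}$, so (\ref{mainTV}) fails. It holds again if $f_n$ is conditioned to be nonsingular at the coordinate points. The proof is the same, because this event has a positive probability independent of $n\ge3$ and involves only coefficients with $k\in J_2$.
\end{rems}

\section{Proof of Theorem \ref{main}}\label{iso2}

Near a coordinate point, $f_n$ is described by the non-Gaussian random entire map
\[
F(y)=\sum_{a\in\Z_+^d}\xi_a\frac{y^a}{\sqrt{a!}}\,,\qquad y\in\R^d,
\]
which appears in \cite{BD} for $d=1$. We need to know that its zeros are nonsingular, although the coefficients may be discrete. Michelen and Yakir \cite{MY} proved a result of this kind for Kac series in one variable. Our proof combines a perturbation of one coefficient with the {\L}ojasiewicz gradient inequality \cite{Lo}: near a zero of a real analytic function $G$ on a real analytic manifold, $|dG|\ge c|G|^\theta$ for some $c>0$ and $0<\theta<1$.

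\begin{lem}\label{weyl}
Let $\xi$ satisfy (\ref{MOM}). Almost surely, $0$ is a regular value of $F$ on $\R^d\setminus\{0\}$. If in addition $\PP(\xi=0)=0$, then for every $T$,
\begin{equation}\label{near}
\lim_{t\to0}\ \limsup_{n\to\infty}\ \PP\bigl\{\min_{r(x)\le T}\de_x(f_n)\le t\bigr\}=0 .
\end{equation}
\end{lem}

\begin{proof}
We prove the first assertion for $(F_1,\dots,F_l)$ by induction on $l$. Condition on $F_1,\dots,F_{l-1}$, and let $M$ be their common zero set in $\R^d\setminus\{0\}$. It is an analytic manifold. It is a countable union of compact sets $E$, on each of which some coordinate $y_i$ does not vanish. Fix such $E$ and $i$. Let $G=F_l|_M$, and let $\mathcal S$ be the set of functions on $M$ that vanish together with their differential at some point of $E$. We must show that $\PP\{G\in\mathcal S\}=0$.

Let $G_m$ be obtained from $G$ by replacing the coefficient of $y_i^m/\sqrt{m!}$ by an independent copy. Let $\mathcal D_m$ be the event that the two coefficients are different and differ by at most $H$. Choose $H$ so that $\beta=\PP(\mathcal D_m)$ is positive. By symmetry between the two coefficients,
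\[
\PP(\{G_m\in\mathcal S\}\cap\mathcal D_m)=\PP(\{G\in\mathcal S\}\cap\mathcal D_m)\longrightarrow\beta\,\PP\{G\in\mathcal S\}.
\]
The limit follows by approximating $\{G\in\mathcal S\}$ by events that depend on finitely many coefficients.

On $\{G_m\in\mathcal S\}\cap\mathcal D_m$ there is $y\in E$ at which $G$ agrees to first order with $ty_i^m/\sqrt{m!}$, for some $0<|t|\le H$. At this point,
\[
0<|G(y)|\le HC_E^m/\sqrt{m!}\,,\qquad |dG(y)|\le C_E\,m\,|G(y)| .
\]
By the {\L}ojasiewicz inequality and compactness, there are $c>0$ and $\theta<1$, depending on $G$, such that $|dG|\ge c|G|^\theta$ on $E\cap\{|G|\le c\}$. For large $m$ these inequalities are incompatible. So almost surely only finitely many of the events $\{G_m\in\mathcal S\}\cap\mathcal D_m$ occur. Their probabilities tend to zero, and $\PP\{G\in\mathcal S\}=0$.

To prove (\ref{near}), it suffices to consider $e_0$. Put $x=(1,y/\sqrt n)/\sqrt{1+|y|^2/n}$, and realize $\xi_{(n-|a|,a)}$ as $\xi_a$. Then
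\[
f_n(x)=\Bigl(1+\frac{|y|^2}n\Bigr)^{-n/2}\sum_{|a|\le n}\Bigl(\frac{n!}{(n-|a|)!\,n^{|a|}}\Bigr)^{1/2}\xi_a\frac{y^a}{\sqrt{a!}}\,.
\]
By dominated convergence, this tends almost surely to $e^{-|y|^2/2}F(y)$ in $C^1$ on compact sets. The rescaled spherical metric tends to the Euclidean one. The limit has no singular zeros, since $F(0)\ne0$, and (\ref{near}) follows.
\end{proof}

The next lemma says that a fixed change of measure near the coordinate points cannot be detected by rotation invariant events. Fix $R$. For large $n$ the set $J=J_R$ has $(d+1)R^d$ elements, labelled independently of $n$. Write $[G]\in\R^{p|J|}$ for the coefficients of a system $G$ with indices in $J$.

\begin{lem}\label{rot}
Let $L$ be a function on $\R^{p|J|}$ that is integrable for the standard Gaussian measure and has mean zero. Then $\E\{\mathbf 1_{\mathcal E}(g_n)L([g_n])\}\to0$, uniformly over all Borel sets $\mathcal E$ invariant under ${\rm SO}(d+1)$.
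\end{lem}

\begin{proof}
By approximation in $L^1$ we may assume that $L$ is bounded and continuous. By invariance, the expectation does not change if $L([g_n])$ is replaced by its Haar average $\bar L_n=\int L([g_n\circ\rho])\,d\rho$. We have
\[
\E\bar L_n^2=\int\E\{L([g_n])\,L([g_n\circ\rho])\}\,d\rho .
\]
Each entry of $[G]$ is a partial derivative of order at most $dR$ of a component of $G$ at some $e_i$, multiplied by a number in $(0,1]$. Differentiating the kernel $\langle x,\rho y\rangle^n$, we find that the covariances between $[g_n]$ and $[g_n\circ\rho]$ are
\[
O\Bigl(n^{2dR}\max_{i,l}|\langle e_i,\rho e_l\rangle|^{\,n-2dR}\Bigr).
\]
For almost every $\rho$ this tends to zero, and the two standard Gaussian vectors converge in law to an independent pair. By dominated convergence, $\E\bar L_n^2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\xi'$ be standard Gaussian, let $A=2d+2$, and fix $\beta>0$. We first record two facts about the law of $f_n$. By Theorem \ref{coupling}, (\ref{mar2}) and (\ref{lip}), if $T$ is large then $\de_x(f_n)\ge r(x)^{-A}$ on $\{r\ge T\}$ with probability at least $1-\beta/2$. With (\ref{near}) this gives $t>0$ such that, for all large $n$,
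\begin{equation}\label{m1}
\PP\{\de_x(f_n)\ge t\,r(x)^{-A}\text{ for all }x\in S^d\}\ge1-\beta .
\end{equation}
Next, let $U$ be the set in Proposition \ref{far}. Apply Theorem \ref{coupling} with $T=c\sqrt R$, and apply (\ref{mar1}) to $g_n$ on the caps covering $U$. For large $R$ we get
\begin{equation}\label{m2}
\PP\{\inf_{x\in U}\de_x(f_n)\le2R^{-1/6}\}\le CR^{-c}+CR^{1/20-1/12}.
\end{equation}

Fix $R\ge2/t$ so large that both (\ref{m2}) and the exceptional probability in Proposition \ref{far} are at most $\beta$. Use the coupling of that proposition. Take $(\xi_k)_{k\in J}$ and standard Gaussian vectors $(\tilde\gamma_k)_{k\in J}$ independent of it and of each other. Set
\[
h_n=\sum_{k\in J}(\xi_k+\sigma\tilde\gamma_k)\mu_k+\sum_{k\notin J}\xi'_k\mu_k
=f_n-\Delta+\sigma\sum_{k\in J}\tilde\gamma_k\mu_k .
\]
With probability at least $1-3\beta$, the event in (\ref{m1}) holds and $\|\Delta\|_x\le\frac12\de_x(f_n)$ for all $x$. By (\ref{loc}), $\|\mu_k\|_x\le C_R\,r(x)^{-A}$ for $k\in J$. So we can fix $\sigma>0$, independent of $n$, such that the last term of $h_n$ has norm less than $\frac12t\,r(x)^{-A}$ at every $x$ with probability at least $1-\beta$. By (\ref{stab}), $f_n$ and $h_n$ are nonsingular and lie in the same chamber with probability at least $1-4\beta$.

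The law of $[h_n]$ is absolutely continuous and does not depend on $n$. The other coefficients of $h_n$ are standard Gaussian and independent of $[h_n]$. Hence the law of $h_n$ has density $1+L([\,\cdot\,])$ with respect to that of $g_n$, with $L$ as in Lemma \ref{rot}. Since ${\rm SO}(d+1)$ is connected, every chamber is rotation invariant. By Lemma \ref{rot}, the upper limit of the supremum in (\ref{mainTV}) is at most $4\beta$. As $\beta$ is arbitrary, the theorem is proved.
\end{proof}

\section{Nonuniversality for Skewed Coefficients}\label{skew1}

Let $d=2$ and $p=1$, and let $n$ be even. A nonsingular curve $Z(F)$ divides $\RP^2$ into the parts $\{F\ge0\}$ and $\{F\le0\}$. Consider the difference of their Euler characteristics,
\[
X(F)=\chi\{F\ge0\}-\chi\{F\le0\},
\]
and put $X(F)=0$ for singular $F$. The number $|X(F)|$ depends only on the isotopy type of the curve. In classical terms it equals $|2(P-N)-1|$, where $P$ and $N$ are the numbers of even and odd ovals.

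\begin{theo}\label{skew}
Let $\xi$ satisfy (\ref{MOM}) and $\PP(\xi=0)=0$, and let $n\to\infty$ through even values. Then $f_n$ is nonsingular with probability tending to one, $\E X(g_n)^2=O(n)$, and $f_n$, $g_n$ can be coupled so that
\begin{equation}\label{shift}
\frac{X(f_n)-X(g_n)}{\sqrt n}\longrightarrow b_*\,\E\xi^3\quad\text{in probability},\qquad
b_*=\frac{5\,\Gamma(1/4)^3}{216\,\pi^2\,\Gamma(3/4)}\approx0.091 .
\end{equation}
If $\E\xi^3\ne0$, the total variation distance between the laws of the isotopy types of $Z(f_n)$ and $Z(g_n)$ has a positive lower limit.
\end{theo}

Together with Theorem \ref{main}, this shows that for plane curves, under (\ref{MOM}) and $\PP(\xi=0)=0$, relation (\ref{TV}) holds {\it if and only if} $\E\xi^3=0$.

\begin{rem}
The effect of skewness on the {\it mean} Euler characteristic of a weakly non-Gaussian isotropic field is known from the work of Matsubara \cite{Ma} and Kuriki and Matsubara \cite{KM}. That work suggested the choice of $X$. Our field is not isotropic and may be discrete, and we need a statement in distribution, so we give a direct proof.
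\end{rem}

\section{Proof of Theorem \ref{skew}}\label{skew2}

{\it An integral formula.} Let $\nabla$ be the gradient on $S^2$, and set $\Gamma_F(x)=F(x)\,x+n^{-1/2}\nabla F(x)\in\R^3$. Then $\de_x(F)\le|\Gamma_F(x)|\le\sqrt2\,\|F\|_x$. For nonsingular $F$, the Poincar\'e--Hopf--Morse formula for the ball shows that the degree of $\Gamma_F/|\Gamma_F|$ is $1-\chi(S^2\cap\{F\le0\})$; see \cite{Ar}. The Euler characteristics of the two parts of $\RP^2$ add up to $1$, so this degree equals $X(F)$.

Let $jF(x)=(u,v,h)\in\R^6$ consist of the value, the gradient and the Hessian at $y=0$ of the function $y\mapsto F(x+y/\sqrt n)$ on $x^\perp$, in an orthonormal frame $\tau_1,\tau_2$. The spherical Hessian of $F$ is $n(h-uI)$. With $\vartheta=1-n^{-1/2}$, we find
\[
\partial_i\Gamma_F=\sqrt n\,\Bigl[\vartheta v_i\,x+\sum_l(h-\vartheta uI)_{il}\,\tau_l\Bigr].
\]
Hence the Kronecker integral for the degree reads
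\begin{equation}\label{kron}
X(F)=\frac n{4\pi}\int_{S^2}\Phi_n(jF(x))\,dx,\qquad
\Phi_n=\frac{u\det(h-\vartheta uI)-\vartheta\,v^T\adj(h-\vartheta uI)\,v}{(u^2+|v|^2)^{3/2}}\,.
\end{equation}
The function $\Phi_n$ is odd and independent of the frame, and $|\Phi_n|\le C|jF|^2/(u^2+|v|^2)$.

\medskip
{\it A comparison ensemble.} For $0<a\le\frac12$, let $\zeta$ be the two-valued random variable with mean $0$, variance $a^2$ and third moment $\E\xi^3$. Put
\[
f_n^a=\sigma g_n+\sum_k\zeta_k\mu_k,\qquad\sigma=\sqrt{1-a^2},
\]
where the $\zeta_k$ are independent copies of $\zeta$, independent of $g_n$. This is a smoothed system, and its coefficients have the same first three moments as $\xi$. We compare it with $g_n$ in Lemmas \ref{var} and \ref{mean}, and then with $f_n$ by Theorem \ref{coupling}.

\begin{lem}\label{local}
Let $X_E(F)$ be the part of the integral (\ref{kron}) over a Borel subset $E$ of a unit cap $K$. There is an absolute constant $\theta>0$ such that, for any two smoothed systems $F,F'$ on one probability space,
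\[
\|X_E(F)-X_E(F')\|_{L^2}\le C\bigl(\E M_K(F-F')\bigr)^\theta .
\]
Here $C$ depends only on a bound for the $L^{200}$ norms of $M_K(F)$ and $M_K(F')$.
\end{lem}

\begin{proof}
We first show that $\|X_E(F)\|_{L^{11/5}}\le C$. Let $x,x'\in K$. Rotate the coordinates so that $x=e_0$ and $x'$ is proportional to $(1,\rho/\sqrt n,0)$, where $\rho\asymp\sqrt n\dist(x,x')$. The Gaussian part of $F$ keeps its law. If $\de_{x'}(F)\le t$, the gradient of $y\mapsto F(1,y/\sqrt n)$ at $(\rho,0)$ is $O(t)$. The Gaussian coefficients of $y_1^2$ and $y_1y_2$ enter the first and the second component of this gradient, respectively, with factors of order $\rho$. They do not affect $\de_x(F)$. By conditioning on everything else and using (\ref{onept}),
\[
\PP\{\de_x(F)\le t,\ \de_{x'}(F)\le t\}\le Ct^3\min(1,t^2/\rho^2).
\]
So $\alpha_t=n\operatorname{area}\{x\in K:\de_x(F)\le t\}$ satisfies $\E\alpha_t^2\le Ct^5\ln(2/t)$ for $t\le1$. Since $\alpha_t\le C$, we get $\|\alpha_t\|_{L^{9/4}}\le Ct^{20/9}\ln(2/t)$. As $20/9>2$, the variable
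\[
n\int_K\de_x(F)^{-2}\,dx\le C+\sum_{i\ge0}4^{i+1}\alpha_{2^{-i}}
\]
is bounded in $L^{9/4}$. Now $|X_E(F)|$ is at most $CM_K(F)^2$ times this variable, and the claim follows from the H\"older inequality with $\frac5{11}=\frac49+\frac1{99}$.

Write $\E M_K(F-F')=t^{10}$. We may assume that $t$ is small. By (\ref{mar1}), outside an event of probability $Ct^{1/2}$ we have $\min_K\de_x(F)\ge t$, $M_K(F)\le1/t$ and $M_K(F-F')\le t^9$. Then the gradient of $\Phi_n$ is $O(t^{-5})$ on the segment between the two jets, and $|X_E(F)-X_E(F')|\le Ct^4$. On the exceptional event we use the $L^{11/5}$ bound and the H\"older inequality.
\end{proof}

\begin{lem}\label{var}
We have $\E X(g_n)^2\le Cn$ and $\Var\bigl(X(f_n^a)-X(g_n)\bigr)\le Ca^\theta n+C_a$, with $C$ independent of $a$.
\end{lem}

\begin{proof}
Take a maximal $n^{-1/2}$-separated set $\{x_l\}\subset S^2$. It has $O(n)$ points. Let $E_l$ be its Voronoi cells, and $K_l\supset E_l$ the unit caps with centers $x_l$. The $m$-th {\it group} of variables consists of the $\gamma_k,\zeta_k$ with $\hat k\in E_m$. A superscript $(m)$ means that this group is replaced by an independent copy. Put $t_{lm}=\sqrt n\,|x_l^+-x_m|$. By (\ref{mv}) and Lemma \ref{weights}, for $F=g_n$ and for $F=f_n^a$,
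\[
\E M_{K_l}(F-F^{(m)})\le Ce^{-ct_{lm}^2},\qquad \E M_{K_l}(f_n^a-g_n)\le Ca .
\]
The sums of $e^{-ct_{lm}^2}$ over $l$ and over $m$ are bounded. By Lemma \ref{local}, $\|X(g_n)-X(g_n^{(m)})\|_{L^2}\le C$. The Efron--Stein inequality, $\Var Y\le\frac12\sum_m\E(Y-Y^{(m)})^2$, gives $\Var X(g_n)\le Cn$. Also $\E X(g_n)=0$, since $X$ is odd.

For $z\in\Omega_x$, the Rosenthal inequality and Lemma \ref{weights} give
\[
\E\Bigl|\sum_k\zeta_k\mu_k(z)\Bigr|^{200}\le C+C_a\,r(x)^{-99}.
\]
So the constant in Lemma \ref{local} can be taken independent of $a$ in all but $C_a$ of the cells. Let $Y_l=X_{E_l}(f_n^a)-X_{E_l}(g_n)$. Outside these exceptional cells,
\[
\|Y_l-Y_l^{(m)}\|_{L^2}\le C\min\bigl(a^\theta,e^{-ct_{lm}^2}\bigr)\le Ca^{\theta/2}e^{-ct_{lm}^2/2}.
\]
In the exceptional cells we have the bound $C_ae^{-ct_{lm}^2}$. It remains to apply the Efron--Stein inequality to $\sum_lY_l$.
\end{proof}

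\begin{lem}\label{mean}
For fixed $a$, $\ n^{-1/2}\,\E X(f_n^a)\to b_*\,\E\xi^3$.
\end{lem}

\begin{proof}
Here the constants may depend on $a$. The entries $u,v_1,v_2,h_{11},h_{22},h_{12}$ of $jg_n(x)$ are independent centered Gaussians, with variances $1,1,1,2-\frac2n,2-\frac2n,1-\frac1n$. For $y\in\R^6$ let
\[
\Psi_n^\sigma(y)=\E\Phi_n(\sigma jg_n+y),\qquad \Psi_n=\Psi_n^1 .
\]
Since $(u^2+|v|^2)^{-1}$ is locally integrable on $\R^3$, these functions are smooth, and each derivative is $O(1+|y|^2)$ uniformly in $n$. They are odd. Let $P_n$ be the cubic term of the Taylor series of $\Psi_n$ at $0$.

Put $j_k=j\mu_k(x)$, so that $\sum|j_k|^2\le C$ and $\E\Phi_n(jf_n^a)=\E\Psi_n^\sigma(\sum\zeta_kj_k)$. Replace the $\zeta_k$ one at a time by independent Gaussians of variance $a^2$. By the Taylor formula, the $k$-th replacement decreases the expectation by
\[
\tfrac16\,\E\xi^3\ \E\,\partial_{j_k}^3\Psi_n^\sigma(Y_k)+O(|j_k|^4),
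\]
where $Y_k$ is the sum of the other terms at that stage. The same replacement argument, applied to third derivatives, gives
\[
\E\,\partial_{j_k}^3\Psi_n^\sigma(Y_k)=\partial^3_{j_k}\Psi_n(0)+O\Bigl(|j_k|^4+|j_k|^3\sum_l|j_l|^3\Bigr).
\]
After all replacements the expectation is $\Psi_n(0)=0$. Since $(\sum|j_k|^3)^2\le C\sum|j_k|^4$, we obtain
\[
\E\Phi_n(jf_n^a)=\E\xi^3\sum_kP_n(j_k)+O\Bigl(\sum_k|j_k|^4\Bigr).
\]
By (\ref{loc}), $n\int\sum|j_k|^4dx\le C\sum w_k^4\le C\ln^2n$. Thus
\begin{equation}\label{mean1}
\E X(f_n^a)=\frac{\E\xi^3}{4\pi}\sum_k\beta_k+O(\ln^2n),\qquad
\beta_k=n\int_{S^2}P_n(j\mu_k(x))\,dx=O(w_k^3).
\end{equation}
The reflection $x_i\mapsto-x_i$ multiplies the integrand by $(-1)^{k_i}$. So $\beta_k=0$ unless all $k_i$ are even, and then $\beta_k$ is eight times the contribution of the positive octant.

We compute $P=\lim P_n$. Write $y=(y_0,y',H)$ and $\rho^2=y_0^2+|y'|^2$. In the limit $\vartheta=1$ and $\E\det h=-1$. Averaging over $h$ gives
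\[
\lim_{n\to\infty}\Psi_n(y)=\E\Bigl[\frac u{|z|}-\frac u{|z|^3}+\frac{u\det H}{|z|^3}-\frac{u^2\tr H+v^T\adj(H)\,v}{|z|^3}\Bigr],
\]
where $z=(u,v)\in\R^3$ is Gaussian with mean $\bar z=(y_0,y')$ and unit covariance. Its density relative to the centered law is $e^{\langle z,\bar z\rangle-\rho^2/2}$. Under the centered law,
\[
\E|z|^{-1}=\omega,\qquad \E|z|=2\omega,\qquad \E|z|^3=8\omega,\qquad \omega=\sqrt{2/\pi}\,.
\]
Expanding the density and averaging over directions, we get
\[
P(y)=\omega\Bigl[\frac{y_0\rho^2}{30}+\frac{y_0\det H}3+\frac{\rho^2\tr H}5-\frac2{15}\bigl(y_0^2\tr H+y'^T\adj(H)\,y'\bigr)\Bigr].
\]

Let $\hat k$ stay in a compact subset of the open octant, and let $t\in\R^2$ be normal coordinates at $\hat k$, multiplied by $\sqrt n$. By Taylor expansion of $\sum k_i\ln x_i$, the function $\mu_k/w_k$ tends to $e^{-|t|^2}$ in $C^2$ on compact sets, uniformly in $k$. Hence
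\[
j\mu_k/w_k\longrightarrow y(t)=e^{-|t|^2}\bigl(1,\,-2t,\,4tt^T-I\bigr).
\]
Substitution gives
\[
P(y(t))=\frac\omega{30}\,e^{-3|t|^2}\bigl(7-60|t|^2+96|t|^4\bigr),\qquad
\int_{\R^2}P(y(t))\,dt=\frac{5\pi\omega}{54}\,.
\]
With the domination (\ref{loc}), we obtain $\beta_k\sim8\cdot\frac{5\pi\omega}{54}\,w_k^3$ for such $k$ with even coordinates. The Stirling formula gives $w_k^2\sim(2\pi n\,\hat k_0\hat k_1\hat k_2)^{-1}$. The points $\hat k$ with even $k$ have asymptotic density $n^2x_0x_1x_2$ with respect to area on the octant $S^2_+$. By (\ref{loc}), the indices with $\min k_i\le\epsilon n$ contribute $O(\epsilon^{1/4}\sqrt n)$ to $\sum w_k^3$. Therefore
\[
\frac1{\sqrt n}\sum_k\beta_k\longrightarrow\frac{20\pi\omega}{27}\,(2\pi)^{-3/2}\int_{S_+^2}(x_0x_1x_2)^{-1/2}dx
=\frac{20\pi\omega}{27}\,(2\pi)^{-3/2}\,\frac{\Gamma(1/4)^3}{4\,\Gamma(3/4)}=4\pi b_* .
\]
With (\ref{mean1}) this proves the lemma.
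\end{proof}

\begin{proof}[Proof of Theorem \ref{skew}]
Fix $a$ and $T$, and couple $f_n$ with $f_n^a$ by Theorem \ref{coupling}, with $A=6$. By (\ref{mar2}), outside an event of probability $C_aT^{-c}$ we have
\begin{equation}\label{ev}
\|f_n-f_n^a\|_x\le r(x)^{-6}<\tfrac13\de_x(f_n^a)\qquad\text{whenever }r(x)\ge T .
\end{equation}
With (\ref{near}), this shows that $f_n$ is nonsingular with probability tending to one.

Let $\phi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $\{r\le T\}$ and to $0$ on $\{r\ge2T\}$, with $|\nabla\phi|\le C\sqrt n$. Put $\Gamma=\phi\,\Gamma_{f_n}+(1-\phi)\Gamma_{f_n^a}$. Suppose that (\ref{ev}) holds and both systems are nonsingular. The segment from $\Gamma$ to $\Gamma_{f_n}$ avoids $0$, so $\Gamma/|\Gamma|$ has degree $X(f_n)$. Moreover $\Gamma=\Gamma_{f_n^a}$ on $\{r\ge2T\}$. Thus $X(f_n)-X(f_n^a)$ is a difference of two Kronecker integrals over $\{r\le2T\}$, a set of area $O(T^2/n)$. On this set the maxima of $|\Gamma|^{-1}$ and $n^{-1/2}|d\Gamma|$ are bounded in probability as $n\to\infty$, by (\ref{near}), (\ref{ev}) and (\ref{mv}). The same holds for $\Gamma_{f_n^a}$. Hence $X(f_n)-X(f_n^a)$ is bounded in probability on the event (\ref{ev}).

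Now sample $g_n$ from its conditional law given $f_n^a$. Given $\beta>0$, choose first $a$ small, then $T$ large, and then $n$ large. By Lemmas \ref{var} and \ref{mean} and the Chebyshev inequality,
\[
\PP\bigl\{|X(f_n)-X(g_n)-b_*\E\xi^3\sqrt n\,|>\beta\sqrt n\bigr\}\le\beta .
\]
A diagonal choice of the couplings gives (\ref{shift}).

Finally, let $b=b_*\E\xi^3\ne0$, and suppose that the total variation distance tends to zero along a subsequence. By Lemma \ref{var} we may assume that $X(g_n)/\sqrt n$ converges in law along it to a symmetric random variable $Y$. Since $|X|$ is an isotopy invariant, $|Y+b|$ and $|Y|$ have the same law. Then
\[
\E\cos tY=\E\cos t(Y+b)=\cos(tb)\,\E\cos tY
\]
for all $t$, which is false for small $t\ne0$.
\end{proof}

\section{Conclusion}\label{conclusion}

For the ensemble (\ref{POLY}), agreement of three moments with the Gaussian ones is enough to determine the asymptotic law of the whole isotopy type, and for plane curves two moments are not enough. A rough count explains this number. A point of the sphere depends on about $N=n^{d/2}$ coefficients, and the sphere consists of about $N$ nearly independent cells. In one cell, the third and fourth cumulants change the probability density by relative amounts $N^{-1/2}$ and $N^{-1}$. The squares of these amounts add over the cells, so the third cumulant survives and the fourth does not.

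Several questions remain open. Theorem \ref{main} has no rate of convergence, because Lemma \ref{weyl} is not quantitative. We have shown that the condition $\E\xi^3=0$ is necessary only for plane curves of even degree. We expect that it can be dropped for $d=1$, but we have not proved this. We also do not know the weakest moment condition under which (\ref{TV}) holds.

\section{Appendix. Proof of Lemmas \ref{approx}, \ref{remez} and \ref{edge}}\label{app}

\begin{proof}[Proof of Lemma \ref{approx}]
Write $k=k^Q$, $\Lambda=2^{\ep s}$ and $t=\sqrt n\,|x^+-\hat k|$. Then $r(x)\le C(2^{s/2}+t)$. The points of $Q^*$ have the form $k+h$, where all $h_i$ are even,
\[
0\le h_i\le6\ell_i\le6\sqrt{k_i}/\Lambda\quad\text{for long }i,
\]
$h_i=0$ for the other $i\ge1$, and $h_0=-\sum_{i\ge1}h_i$. In particular, $\sqrt n\,|\widehat{k+h}-\hat k|\le C$.

Suppose that $t\ge\sqrt\Lambda$. By (\ref{loc}), $|\mu_{k+h}(z)|\le Ce^{-t^2/8}$ on $Q^*$. Both $2^s$ and $r(x)$ are bounded by a constant times a power of $t$, so $v=0$ has the required property.

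Suppose that $t<\sqrt\Lambda$. Let $i$ run over $0$ and the long directions. Then $k_i\ge c\Lambda^4$ and $nz_i^2/k_i=1+O(\sqrt{\Lambda/k_i})$. Since the $h_i$ are even and add up to zero,
\[
\mu_{k+h}(z)=\mu_k(z)\exp\Bigl\{\frac12\sum_i\Bigl[h_i\ln\frac{nz_i^2}{k_i}+h_i\ln k_i+\ln\Gamma(k_i+1)-\ln\Gamma(k_i+1+h_i)\Bigr]\Bigr\}.
\]
Regard the long $h_i$ as complex variables in the polydisc $|h_i|\le\sqrt{k_i/\Lambda}$. There $|h_0|\le C\sqrt{k_0/\Lambda}$, because $k_0\ge n/(d+1)$. The first term in each bracket is bounded. The other three add up to $O(|h_i|(1+|h_i|)/k_i)=O(1)$, since $(\ln\Gamma)'(w)=\ln w+O(1/|w|)$ in the right half-plane. So the right side is holomorphic and bounded by $C$ in the polydisc. The points of $Q^*$ lie in this polydisc shrunk by the factor $6\Lambda^{-1/2}$. Hence the Taylor polynomial of degree $D$ approximates $\mu_{k+h}(z)$ on $Q^*$ within $C\Lambda^{-(D+1)/2}$. Since now $r(x)\le C2^{s/2}$, it suffices to take $\ep(D+1)\ge2d+4+A$.
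\end{proof}

\begin{proof}[Proof of Lemma \ref{remez}]
Let $d'$ be the number of long directions. Rescale the long variables affinely so that $Q$ becomes a grid in $[0,1)^{d'}$ with steps $1/\ell_i$. Then $Q^*\subset[0,3]^{d'}$. Normalize $u$ so that its maximum modulus on $[0,3]^{d'}$ is $1$. These polynomials form a compact set, and each has a zero set of measure zero. So there is $\beta=\beta(d,D)>0$ such that $\{|u|\le2\beta\}\cap[0,1]^{d'}$ has measure at most $1/(4d+4)$.

The gradient of $u$ is bounded, and the steps are small when $R_0$ is large. So every grid cell whose corner satisfies $|u|\le\beta$ lies in this set. Thus at most $|Q|/(4d+4)\le N_Q/2$ points of $Q$ satisfy $|u|\le\beta$, and $|u|_Q^2\ge\beta^2N_Q/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{edge}]
We omit the subscript $Q$, and note that $N$ is large when $R_0$ is. Let $\varphi$ be the characteristic function of $\xi$, so that $\hat\nu(u)=\prod_{k\in B}\varphi(u(k))$. Choose $t_0>0$ such that $|\varphi(t)|\le e^{-t^2/4}$ for $|t|\le t_0$, and the same for $\xi'$. Put $\tau=t_0/(2C_1C_2)$. By Lemma \ref{remez},
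\[
|\hat\nu(u)|\le e^{-|u|^2/4}\quad\text{for }|u|\le2\lambda,\qquad
\sum_{k\in B}|u(k)|^l\le CN^{1-l/2}|u|^l\quad\text{for }2\le l\le5 .
\]
Set
\[
P_3(u)=\frac{\E\xi^3}6\sum_{k\in B}(iu(k))^3,\qquad P_4(u)=\frac{\E\xi^4-3}{24}\sum_{k\in B}(iu(k))^4 .
\]
By (\ref{MOM}), $\ln\varphi(t)$ equals its Taylor polynomial of degree four up to $O(|t|^{4+\eta})$. Hence, for $|u|\le N^{1/6}$,
\[
\hat\nu(u)=e^{-|u|^2/2}\Bigl[1+P_3+P_4+\tfrac12P_3^2+O\bigl(N^{-1-\eta/2}(1+|u|)^{12}\bigr)\Bigr].
\]
Let $\mathsf g$ be the standard Gaussian density on $V_Q$. Fourier inversion gives
\begin{equation}\label{sup}
\sup_y\bigl|(\nu*\psi_\lambda)(y)-(1+H_1(y)+H_2(y))\,\mathsf g(y)\bigr|\le CN^{-1-\eta/2}.
\end{equation}
Here $H_1$ and $H_2$ are the polynomials corresponding to $P_3$ and $P_4+\frac12P_3^2$. They have Gaussian mean zero and do not depend on $\lambda$, and
\[
|H_1(y)|\le CN^{-1/2}(1+|y|)^3,\qquad |H_2(y)|\le CN^{-1}(1+|y|)^6 .
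\]
The polynomial $H_1$ is the same for $\xi$ and $\xi'$, since their third moments agree.

Let $Y$ be the ball $|y|\le N^\beta$, where $\beta=\eta/(8\dim V_Q)$. Its volume is $O(N^{\eta/8})$, and $|H_1|+|H_2|\le\frac12$ on it. Define $q$ as the probability density proportional to $(1+H_1+H_2)\,\mathsf g\,\mathbf 1_Y$, and define $q'$ similarly. The normalizing constants are $1+O(N^{-2})$. On $Y$ we have $q'\ge\mathsf g/3$ and $|q-q'|\le CN^{-1}(1+|y|)^6\mathsf g$. This proves the second estimate of the lemma.

By (\ref{sup}), the integral of $|\nu*\psi_\lambda-q|$ over $Y$ is $O(N^{-1-\kappa})$. The integral over the complement of $Y$ is at most
\[
\|\psi_1\|_1\,\PP\{|S|>N^\beta/2\}+\int_{|y|>N^\beta/2}|\psi_\lambda(y)|\,dy .
\]
The last term is $O(N^{-2})$. To bound the probability, replace $\xi_k$ by $\bar\xi_k=\xi_k\mathbf 1_{\{|\xi_k|\le\sqrt N\}}$. This changes $S$ with probability $O(N^{-1-\eta/2})$. For a unit vector $u$, the sum $\sum\bar\xi_ku(k)$ has independent terms bounded by $C_1$, variance at most $1$, and mean at most $\sqrt N\,|\E\bar\xi_k|\le1$ in absolute value. By the Rosenthal inequality each of its moments is bounded. Hence $\PP\{|S|>N^\beta/2\}\le CN^{-1-\eta/2}$. The same argument applies to $\xi'$.
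\end{proof}

\end{document}
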